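\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{tikz}
\usepackage[colorlinks=true,linkcolor=blue!45!black,citecolor=blue!45!black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\relint}{\operatorname{relint}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\arcosh}{\operatorname{arcosh}}
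\newcommand{\ip}[2]{\langle #1,#2\rangle}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt,topsep=4pt}

\begin{document}

\title[Compact right-angled $4$-polytopes]{On the classification of compact right-angled hyperbolic $4$-polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact right-angled polytope in hyperbolic $4$-space is a union of tiles of a tessellation by right-angled $120$-cells. Hence the volumes of these polytopes are exactly the positive integer multiples of $34\pi^2/3$, their five smallest facet numbers are $120$, $226$, $332$, $433$ and $438$, and their reflection groups are all commensurable. This strengthens the minimality theorem of Guo and Zheng and answers both of their questions. The proof uses no computer calculation.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

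A convex polytope in hyperbolic space $\HH^n$ is called \emph{right-angled} when adjacent facets always meet orthogonally. Compact right-angled polytopes exist only for $n\le4$~\cite{Vin85,PV05}. In the plane they are the right-angled polygons, which can have any number of sides from five on. In $\HH^3$ they were classified by Pogorelov~\cite{Pog67} and Andreev~\cite{And70}: they correspond to the simple $3$-polytopes, other than the tetrahedron, without prismatic $3$- and $4$-circuits. The smallest one is the regular right-angled dodecahedron $D$.

This leaves dimension four, where the basic example is the regular right-angled $120$-cell $Z$. It has $120$ facets isometric to $D$ and volume $34\pi^2/3$. Repeated reflection of $Z$ in its facets tessellates $\HH^4$, and every convex union of finitely many tiles is again right-angled. The simplest such union is the \emph{double} of $Z$, made of two tiles with a common facet, which has $226$ facets.

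Potyagailo and Vinberg~\cite{PV05} asked whether $120$ is the least possible number of facets. Guo and Zheng~\cite[Theorem~1.1]{GZ26} recently gave a computer-assisted proof that it is, and that only $Z$ attains it. They deduced that every other compact right-angled $4$-polytope has at least $121$ facets, at least $606$ vertices and volume at least $23\pi^2/2$, and they asked for the second smallest number of facets and for the polytope of second smallest volume~\cite[Section~8]{GZ26}. For ideal right-angled $4$-polytopes, the smallest and the second smallest volume were found by Kolpakov~\cite{Kol12,Kol26}.

We answer these questions by determining all compact right-angled $4$-polytopes.

\begin{theorem}\label{thm:main}
Every compact right-angled polytope $P\subset\HH^4$ is a union of tiles of a tessellation of $\HH^4$ generated by the reflections in the facets of a right-angled $120$-cell.
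\end{theorem}

The tessellation is determined by $P$, and we write $q(P)$ for the number of tiles in $P$. Counting the facets of a union of tiles gives the following sharp form of the results of~\cite{GZ26}.

\begin{corollary}\label{cor:numbers}
Let $P\subset\HH^4$ be a compact right-angled polytope and let $q=q(P)$.
\begin{enumerate}
\item We have $\Vol(P)=34\pi^2q/3$ and $94q+26\le f_3(P)\le106q+14$. Every integer $q\ge1$ occurs.
\item The five smallest values of $f_3(P)$ are $120$, $226$, $332$, $433$ and $438$.
\item If $P$ is not isometric to $Z$, then
\[
 f_0(P)\ge1160,\quad f_1(P)\ge2320,\quad f_2(P)\ge1386,\quad f_3(P)\ge226,\quad \Vol(P)\ge\frac{68\pi^2}{3}.
\]
Each of these bounds is attained by the double of $Z$ and by no other polytope.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:main} also yields a four-dimensional counterpart of the theorem of Pogorelov and Andreev. Let $K_1,K_2$ be flag triangulations of the $3$-sphere, and let $v_i$ be a vertex of $K_i$. Given an isomorphism between the links of $v_1$ and $v_2$, delete the open stars of these vertices and identify the two links. We call the result a \emph{vertex sum} of $K_1$ and $K_2$.

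\begin{corollary}\label{cor:andreev}
A triangulation of the $3$-sphere is dual to the boundary of a compact right-angled polytope in $\HH^4$ if and only if it can be built from copies of the boundary of the $600$-cell by repeated vertex sums.
\end{corollary}

\begin{corollary}\label{cor:groups}
The reflection group of a compact right-angled polytope $P\subset\HH^4$ is conjugate to a subgroup of index $q(P)$ in the reflection group of $Z$. In particular, all these groups are arithmetic, and any two are commensurable up to conjugacy.
\end{corollary}

The right angles are essential here, since compact Coxeter polytopes in $\HH^4$ fall into infinitely many commensurability classes~\cite{BDR23}.

\subsection*{Outline of the proof}
Let $\ell_0$ be the edge length of $Z$. Call a compact right-angled polytope of dimension two, three or four \emph{tiled} if the length of each of its edges is an integer multiple of $\ell_0$. A $4$-polytope is tiled exactly when it satisfies the conclusion of Theorem~\ref{thm:main} (Lemma~\ref{lem:tiled}).

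Suppose that $P$ is not tiled. Fix an interior point $o$, and among the untiled facets choose one, $B$, that is farthest from $o$. An untiled face of $B$ belongs to a second untiled facet, which is no farther from $o$ than $B$ is. It follows that every untiled face of $B$ lies at a distance $d$ with $\sinh d<1$ from the projection $x$ of $o$ to $B$.

The main step is a statement in dimension three: a right-angled polyhedron whose untiled faces are all this close to one point is tiled (Proposition~\ref{prop:local}). To prove it, we look at an untiled face $G$ from the projection of $x$ to $G$. Each stretch of $\partial G$ that borders on tiled faces can be replaced by one or two sides of a regular pentagon. The closeness to $x$ forces the vertices of the resulting polygon to subtend more than $\pi/3$ on average, so this polygon is a pentagon. These pentagons occur in rings of five, and such a ring is rigid. It consists of regular pentagons, which makes $G$ tiled after all.

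\subsection*{Earlier ideas used in the proof}
The closest earlier result is~\cite[Theorem~7.1]{GZ26}. It gives the conclusion of Theorem~\ref{thm:main} when every facet is one of four polyhedra, each made of at most three dodecahedra. Lemma~\ref{lem:pentagon} below is taken from that paper, and our use of one dodecahedron to control a whole stretch of tiled faces extends the observation in~\cite[Lemma~5.2]{GZ26} that adjacent regular pentagons lie on a common dodecahedron. We use neither the main theorem nor the computations of~\cite{GZ26}, so we also obtain a new proof of that theorem.

Studying a hyperbolic polytope near the facet farthest from an interior point is an idea of Nikulin~\cite{Nik80}. It is akin to the remark that a ball in a packing of $\RR^3$ touches at most twelve balls at least as large as itself; see Kuperberg and Schramm~\cite{KS94}, who also build packings from chains of $600$-cells. Here the idea is applied to the farthest \emph{untiled} facet.

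\subsection*{Organization}
Section~\ref{sec:prelim} contains the facts we need about right-angled polytopes, polygons and tessellations. The three-dimensional statement is proved in Section~\ref{sec:local}. Section~\ref{sec:farthest} derives Theorem~\ref{thm:main} and Corollaries~\ref{cor:andreev} and~\ref{cor:groups}. Section~\ref{sec:numbers} proves Corollary~\ref{cor:numbers} and lists two questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Right-angled polytopes}\label{subsec:ra}
We regard $\HH^n$ as the upper sheet of the hyperboloid $\ip xx=-1$ in $\RR^{n,1}$. For a facet $F$ of a polytope $X$, let $H_F$ be its hyperplane and $e_F$ its outward unit normal, so that $X$ is defined by the inequalities $\ip x{e_F}\le0$. The number of $i$-dimensional faces of $X$ is $f_i(X)$. A compact right-angled polytope $X$ has the following standard properties~\cite{Vin85,PV05}.
\begin{enumerate}[label=\textup{(F\arabic*)}]
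\item $X$ is simple, and its faces of dimension at least two are compact right-angled polytopes. If $F,G$ are adjacent facets, then $e_G$ is the outward unit normal of $F\cap G$ as a facet of $F$. A compact right-angled polygon has at least five sides.
\item Adjacent facets satisfy $\ip{e_F}{e_G}=0$. If $F\ne G$ are not adjacent, then $H_F$ and $H_G$ are ultraparallel, and $\ip{e_F}{e_G}=-\cosh\dist(H_F,H_G)<-1$.
\end{enumerate}
For $x\in\inter X$ we define the \emph{height} of a facet $F$ by
\[
 h_x(F)=-\ip x{e_F}=\sinh\dist(x,H_F)>0,
\]
and we write $x_F$ for the orthogonal projection of $x$ to $H_F$.

\begin{lemma}\label{lem:projection}
Let $F$ be a facet of a compact right-angled polytope $X$ and let $x\in\inter X$. Then $x_F\in\relint F$, and for every facet $G$ adjacent to $F$,
\begin{equation}\label{eq:projection}
 h_{x_F}(F\cap G)=\frac{h_x(G)}{\sqrt{1+h_x(F)^2}}.
\end{equation}
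\end{lemma}

\begin{proof}
With $h=h_x(F)$ we have $x_F=(x+he_F)/\sqrt{1+h^2}$. For a facet $G\ne F$, property~(F2) gives $\ip{x+he_F}{e_G}\le-h_x(G)<0$, and the first inequality is an equality if $G$ is adjacent to $F$.
\end{proof}

We need the uniqueness part of Andreev's theorem~\cite{And70}; see also~\cite{RHD07}.

\begin{theorem}[Andreev]\label{thm:andreev}
A combinatorial isomorphism between two compact right-angled polyhedra in $\HH^3$ is induced by an isometry.
\end{theorem}

A simple $3$-polytope with only pentagonal faces is combinatorially a dodecahedron. So a compact right-angled polyhedron with only pentagonal faces is isometric to $D$.

\subsection{Right-angled polygons}\label{subsec:polygons}
The side lengths $x_i$ of a right-angled pentagon or hexagon, numbered cyclically, satisfy~\cite[Chapter~2]{Bus92}
\begin{align}
 \cosh x_i&=\coth x_{i-1}\coth x_{i+1}=\sinh x_{i+2}\sinh x_{i+3}&&\text{(pentagon)},\label{eq:pentagon}\\
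 \cosh x_i\sinh x_{i-1}\sinh x_{i+1}&=\cosh x_{i-1}\cosh x_{i+1}+\cosh x_{i+3}&&\text{(hexagon)}.\label{eq:hexagon}
\end{align}
Put $\varphi=(1+\sqrt5)/2$ and $\ell_0=\arcosh\varphi$. Then $\sinh\ell_0=\coth\ell_0=\sqrt\varphi>1$. The regular right-angled pentagon has sides of length $\ell_0$, and the lines of any two nonadjacent sides are at distance $\ell_0$.

\begin{lemma}[{\cite[Lemma~2.4(i)]{GZ26}}]\label{lem:pentagon}
If two sides of a right-angled pentagon have length $\ell_0$, then all five do.
\end{lemma}

\begin{proof}
By~\eqref{eq:pentagon}, $x_{i-1}=x_{i+1}=\ell_0$ implies $x_i=\ell_0$. So we may assume $x_1=x_2=\ell_0$. Then $x_4=\ell_0$ by the second equality in~\eqref{eq:pentagon}, and the first remark gives $x_3=x_5=\ell_0$.
\end{proof}

Let $e_i$, $i\in\ZZ/5$, be the outward unit normals of a regular right-angled pentagon, in cyclic order. They are the vertices of a regular Euclidean pentagon in an affine plane. Hence $e_2-e_{-1}=\varphi(e_1-e_0)$ and $e_{-2}-e_1=\varphi(e_{-1}-e_0)$. Adding these equations gives
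\begin{equation}\label{eq:relation}
 \varphi^2(e_1+e_{-1})=e_2+e_{-2}+2\varphi\,e_0.
\end{equation}

Now let $y$ be an interior point of a compact right-angled polygon $G$. By Lemma~\ref{lem:projection}, the perpendicular from $y$ to a side $s$ ends in the interior of $s$. These perpendiculars cut $G$ into convex quadrilaterals, one at each vertex. Let $\angle_y(s,s')\in[0,\pi]$ be the angle between the perpendiculars to $s$ and $s'$, and put $\alpha=h_y(s)$ and $\beta=h_y(s')$. If $u$ is the unit tangent vector at $y$ of the perpendicular to $s$, then $e_s=\sqrt{1+\alpha^2}\,u+\alpha y$. Therefore
\begin{equation}\label{eq:angle}
 \cos\angle_y(s,s')=\frac{\alpha\beta+\ip{e_s}{e_{s'}}}{\sqrt{(1+\alpha^2)(1+\beta^2)}}.
\end{equation}
In particular, each of the quadrilaterals has an acute angle at $y$.

\begin{lemma}\label{lem:angles}
Suppose that $\alpha<1$ and $\beta<1$.
\begin{enumerate}
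\item If $s$ and $s'$ are adjacent, then $\angle_y(s,s')>\pi/3$.
\item If the lines of $s$ and $s'$ are at distance $\ell_0$, then $\angle_y(s,s')>3\pi/5$.
\item If these lines are at distance $\ell_0$ and $\alpha+\beta<3/2$, then $\angle_y(s,s')>2\pi/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
In~(i) the right side of~\eqref{eq:angle} is the product of $\alpha/\sqrt{1+\alpha^2}$ and $\beta/\sqrt{1+\beta^2}$, so it is less than $1/2$. In~(ii) the numerator is $\alpha\beta-\varphi<1-\varphi<0$ and the denominator is less than $2$. So the quotient is less than $(1-\varphi)/2=\cos(3\pi/5)$. For~(iii), note that
\[
 2\alpha\beta+\frac{\alpha^2+\beta^2}{2}=\alpha\beta+\frac{(\alpha+\beta)^2}{2}\le\frac34(\alpha+\beta)^2<\frac{27}{16}<\sqrt5=2\varphi-1.
\]
Thus $2(\varphi-\alpha\beta)>1+(\alpha^2+\beta^2)/2\ge\sqrt{(1+\alpha^2)(1+\beta^2)}$, and the cosine is less than $-1/2$.
\end{proof}

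\subsection{Standard tessellations and tiled polytopes}\label{subsec:tessellations}
Let $n\in\{2,3,4\}$, and let $R_2$ be the regular right-angled pentagon, $R_3=D$ and $R_4=Z$. All edges of $R_n$ have length $\ell_0$. A \emph{standard tessellation} of $\HH^n$ is the tessellation generated by the reflections in the facets of an isometric copy of $R_n$. It is determined by any one of its tiles. Its \emph{walls} are the hyperplanes spanned by facets of tiles. We use the following properties; see~\cite{Vin85,Dav08} for the general theory.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item The walls form a locally finite family, and the tiles are the closures of the components of the complement of their union. Each wall is a union of facets of tiles, and a wall that meets a tile contains a facet of that tile. Distinct walls that meet are orthogonal.
\item A line that is the intersection of $n-1$ walls is a union of edges of tiles. So the walls orthogonal to it cross it at intervals of length $\ell_0$.
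\item Any $n$ pairwise orthogonal hyperplanes through a point are walls of exactly one standard tessellation.
\end{enumerate}
Property~(T3) holds because the common point must be a vertex of a tile in each orthant, and, by regularity, there is exactly one copy of $R_n$ having a given orthant as a corner.

Let $X\subset\HH^n$ be a compact right-angled polytope. For a vertex $v$ of $X$, let $\cT_v$ be the standard tessellation whose walls include the hyperplanes of the $n$ facets at $v$. If $vw$ is an edge of $X$, then $n-1$ of the facets at $w$ contain $v$, and the last one is orthogonal to $vw$. So~(T2) and~(T3) give
\begin{equation}\label{eq:edge}
 \cT_v=\cT_w\quad\Longleftrightarrow\quad\dist(v,w)\in\ell_0\ZZ.
\end{equation}

\begin{definition}
A compact right-angled polytope of dimension $2$, $3$ or $4$ is \emph{tiled} if the lengths of all its edges lie in $\ell_0\ZZ$, and \emph{untiled} otherwise.
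\end{definition}

Clearly, a polytope of dimension $3$ or $4$ is tiled if and only if all its facets are.

\begin{lemma}\label{lem:tiled}
A compact right-angled polytope $X\subset\HH^n$ is tiled if and only if it is a union of tiles of a standard tessellation. This tessellation is then unique.
\end{lemma}

\begin{proof}
By~(T1), $X$ is a union of tiles of $\cT$ if and only if the hyperplanes of all its facets are walls of $\cT$. This means that $\cT_v=\cT$ for all vertices $v$. Now apply~\eqref{eq:edge} and the connectedness of the edge graph of $X$.
\end{proof}

\begin{lemma}\label{lem:near}
Let $x$ be an interior point of a tile $D_0$ of a standard tessellation of $\HH^3$. Every wall at distance less than $\ell_0$ from $x$ contains a face of $D_0$.
\end{lemma}

\begin{proof}
First note that the planes of nonadjacent faces of $D$ are at distance at least $\ell_0$. Indeed, two such faces are either joined by an edge orthogonal to both, or opposite. Opposite faces are farther apart, because the inner product of two face normals decreases as the angle between the face centres, seen from the centre of $D$, increases.

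Let $\Pi$ be a wall with $\dist(x,\Pi)<\ell_0$, and let $x'$ be the projection of $x$ to $\Pi$. Choose a tile $D'$, on the same side of $\Pi$ as $x$, that has a face $Q\subset\Pi$ containing $x'$. The segment $x'x$ stays in the halfspaces of the five faces of $D'$ adjacent to $Q$, since their planes are orthogonal to $\Pi$. It is too short to reach the planes of the six faces disjoint from $Q$. Hence $x\in D'$, and so $D'=D_0$.
\end{proof}

\section{Polyhedra whose untiled faces are close to a point}\label{sec:local}

This section is devoted to the following statement.

\begin{proposition}\label{prop:local}
Let $B\subset\HH^3$ be a compact right-angled polyhedron and let $x\in\inter B$. If $h_x(G)<1$ for every untiled face $G$ of $B$, then $B$ is tiled.
\end{proposition}

We fix $B$ and $x$ as in the proposition. The hypothesis survives a small displacement of $x$, so we may assume that $x$ lies on no wall of the finitely many tessellations $\cT_v$, where $v$ is a vertex of $B$. We shall use the following consequence of~\eqref{eq:edge} twice.
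\begin{equation}\label{eq:criterion}
 \parbox{0.85\textwidth}{\emph{If a face $G$ of $B$ and all faces adjacent to it lie in walls of one standard tessellation, then $G$ is tiled.}}
\end{equation}

\subsection{Runs}\label{subsec:runs}
Let $G$ be an untiled face of $B$ and put $y=x_G$. A side of $G$ is \emph{smooth} if the other face of $B$ containing it is tiled, and \emph{rough} if that face is untiled. The length of a smooth side lies in $\ell_0\ZZ$, so $G$ has at least one rough side. By~\eqref{eq:projection} and the hypothesis,
\begin{equation}\label{eq:rough}
 h_y(s)<1\qquad\text{for every rough side $s$ of $G$.}
\end{equation}

A \emph{run} of $G$ is a maximal nonempty path of smooth sides. The rough sides immediately before and after a run are said to \emph{flank} it. By~\eqref{eq:edge}, the tessellation $\cT_v$ is the same for all vertices $v$ of a run $\rho$, including its two ends. We denote it by $\cT_\rho$, and we let $D_\rho$ be its tile containing $x$.

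\begin{lemma}\label{lem:run}
Let $\rho$ be a run of $G$, flanked by $s=G\cap S$ and $s'=G\cap S'$. The planes of $G$, $S$ and $S'$ contain faces of $D_\rho$, with the same outward normals. If $Q_\rho$ is the face of $D_\rho$ in the plane of $G$, then $y\in\relint Q_\rho$, and the lines of $s$ and $s'$ contain two distinct nonadjacent sides $\sigma,\sigma'$ of $Q_\rho$.
\end{lemma}

\begin{proof}
Each of $G,S,S'$ contains a vertex of $\rho$, and hence lies in a wall of $\cT_\rho$. These faces are untiled, so their heights are less than $1<\sinh\ell_0$. By Lemma~\ref{lem:near}, their planes contain faces of $D_\rho$. The outward normals agree because $x$ is interior to both $B$ and $D_\rho$. Lemma~\ref{lem:projection}, applied to $D_\rho$, gives $y\in\relint Q_\rho$. The planes of $S$ and $S'$ are orthogonal to that of $G$, so by~(F2) they cut out sides $\sigma$ and $\sigma'$ of $Q_\rho$.

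Suppose that $\sigma$ and $\sigma'$ are equal or adjacent. Then $s$ and $s'$ are equal or adjacent, by~(F2) for the polygon $G$. Since $\rho$ is nonempty, this means that $\partial G=s\cup\rho\cup s'$. Every face adjacent to $G$ then contains a vertex of $\rho$, and so lies in a wall of $\cT_\rho$. By~\eqref{eq:criterion}, $G$ is tiled, a contradiction.
\end{proof}

The perpendiculars from $y$ to $s$ and $s'$ are also the perpendiculars to $\sigma$ and $\sigma'$. Extended to rays, they divide the plane of $G$ into two sectors. The one containing $\rho$ is the \emph{sector of $\rho$}, and we denote its angle by $\omega(\rho)$. Since $\sigma$ and $\sigma'$ are not adjacent, this sector contains either one or two whole sides of $Q_\rho$. We call them the \emph{new sides} of $\rho$, and we call $\rho$ \emph{short} in the first case and \emph{long} in the second (Figure~\ref{fig:runs}).

\begin{figure}[ht]
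\centering
\begin{tikzpicture}[scale=1.05,line join=round,line cap=round,font=\footnotesize]
\begin{scope}
 \fill[black!13] (-1,0)--(-1,-0.8)--(1,-0.8)--(1,0)--cycle;
 \draw[black!55] (-1,0.6)--(0,1.25)--(1,0.6);
 \draw[line width=1pt,densely dashed] (-1,-0.8)--(1,-0.8);
 \draw[line width=0.7pt] (-1,1.2)--(-1,-1.6) (1,1.2)--(1,-1.6);
 \draw[line width=1.8pt] (-1,-1.6)--(0,-2.2)--(1,-1.6);
 \draw[dotted] (-1,0)--(1,0);
 \fill (0,0) circle (1.3pt);
 \node[above] at (0,0) {$y$};
 \node at (0,0.75) {$Q_\rho$};
 \node[left] at (-1,0) {$s$};
 \node[right] at (1,0) {$s'$};
 \node at (0.75,-2.1) {$\rho$};
 \node at (0,-2.75) {(a)};
\end{scope}
\begin{scope}[xshift=4.8cm]
 \fill[black!13] (-1,0)--(-1,-0.6)--(0,-1.25)--(1,-0.6)--(1,0)--cycle;
 \draw[black!55] (-1,0.8)--(1,0.8);
 \draw[line width=1pt,densely dashed] (-1,-0.6)--(0,-1.25)--(1,-0.6);
 \draw[line width=0.7pt] (-1,1.2)--(-1,-1.4) (1,1.2)--(1,-1.4);
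 \draw[line width=1.8pt] (-1,-1.4)--(-0.5,-2.2)--(0.5,-2.2)--(1,-1.4);
 \draw[dotted] (-1,0)--(1,0);
 \fill (0,0) circle (1.3pt);
 \node[above] at (0,0) {$y$};
 \node at (0.55,0.5) {$Q_\rho$};
 \node[left] at (-1,0) {$s$};
 \node[right] at (1,0) {$s'$};
 \node at (1,-2) {$\rho$};
 \node at (0,-2.75) {(b)};
\end{scope}
\end{tikzpicture}
\caption{(a)~A short run and (b)~a long run. The run is bold, its new sides are dashed, and the part of $Q_\rho$ in its sector is shaded. Lengths and angles are not drawn faithfully.}\label{fig:runs}
\end{figure}

If $\rho$ is short, its sector contains two of the five quadrilaterals into which the perpendiculars from $y$ cut $Q_\rho$. Both are acute at $y$, so $\omega(\rho)<\pi$ and $\omega(\rho)=\angle_y(\sigma,\sigma')$. If $\rho$ is long, the same argument shows that the complementary sector has angle less than $\pi$. Together with~\eqref{eq:rough} and Lemma~\ref{lem:angles}(ii), this gives
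\begin{equation}\label{eq:omega}
 \omega(\rho)>\frac{3\pi}{5}\quad\text{if $\rho$ is short},\qquad \omega(\rho)>\pi\quad\text{if $\rho$ is long}.
\end{equation}

\subsection{The reduced polygon}\label{subsec:reduced}
The sectors of different runs of $G$ have disjoint interiors. In the sector of each run $\rho$, replace the part of $G$ by the part of $Q_\rho$. Call the result the \emph{reduced polygon} $G^*$. If $G$ has no runs, then $G^*=G$.

The pieces fit together along the perpendiculars from $y$ to the rough sides, and the boundary is straight at the feet of these perpendiculars. Thus $G^*$ is a polygon, star-shaped about $y$, all of whose interior angles are right. In particular it is convex. It has one side on the line of each rough side of $G$. Its other sides are the new sides of the runs, and these have length $\ell_0$.

Let $a$ be the number of vertices of $G$ that lie between two rough sides, $b$ the number of short runs, and $c$ the number of long runs. Counting the vertices of $G^*$, we find
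\begin{equation}\label{eq:count}
 f_0(G^*)=a+2b+3c\ge5.
\end{equation}
The perpendiculars to the rough sides divide the full angle at $y$ into $a+b+c$ sectors. By~\eqref{eq:rough} and Lemma~\ref{lem:angles}(i), each of the $a$ sectors belonging to vertices has angle greater than $\pi/3$. With~\eqref{eq:omega} we obtain
\begin{equation}\label{eq:budget}
 \frac a3+\frac{3b}{5}+c<2.
\end{equation}

\begin{lemma}\label{lem:notregular}
The reduced polygon of an untiled face $G$ is not a regular pentagon. Consequently, if it is a pentagon, then it has at most one side of length $\ell_0$.
\end{lemma}

\begin{proof}
Suppose that $G^*$ is a regular pentagon. Then $G$ has a run, since otherwise $G=G^*$ would be tiled. For every run $\rho$, the regular pentagons $G^*$ and $Q_\rho$ have a common side and a common interior point $y$, so $Q_\rho=G^*$. Hence $D_\rho$ is the dodecahedron that has $G^*$ as a face and lies on the side of $x$. It does not depend on $\rho$, and neither does $\cT=\cT_\rho$.

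A face of $B$ across a smooth side of $G$ contains a vertex of a run, so it lies in a wall of $\cT$. A face across a rough side lies in the plane orthogonal to $G$ through a side of $G^*$, which is also a wall of $\cT$. By~\eqref{eq:criterion}, $G$ is tiled, a contradiction. The second assertion now follows from Lemma~\ref{lem:pentagon}.
\end{proof}

\begin{lemma}\label{lem:short}
Every run of every untiled face is short.
\end{lemma}

\begin{proof}
Suppose that $G$ has a long run $\rho$. By~\eqref{eq:count} and~\eqref{eq:budget}, we have $c=1$, $a+2b\ge2$ and $a/3+3b/5<1$. So $(a,b)$ is $(2,0)$, $(0,1)$ or $(1,1)$. In the first two cases $G^*$ is a pentagon with at least two new sides, contrary to Lemma~\ref{lem:notregular}.

Let $(a,b)=(1,1)$. Then $G$ has three rough sides, namely the sides $s,s'$ flanking $\rho$ and a side $t$. After interchanging $s$ and $s'$ if necessary, $t$ is adjacent to $s'$ and is separated from $s$ by the short run. The sides of the hexagon $G^*$ lie, in cyclic order, on the lines of
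\[
 s,\quad m_1,\quad m_2,\quad s',\quad t,\quad m_3,
\]
where $m_1,m_2$ are the new sides of $\rho$ and $m_3$ is the new side of the short run. Let $\lambda$ be the length of the side of $G^*$ on the line $L$ of $s'$. The side opposite $m_2$ is $m_3$, so~\eqref{eq:hexagon}, applied at $m_2$, reads
\[
 \varphi\sinh\ell_0\sinh\lambda=\varphi\cosh\lambda+\varphi.
\]
Thus $\coth(\lambda/2)=\sinh\ell_0=\coth\ell_0$, that is, $\lambda=2\ell_0$.

This side of $G^*$ and the side $\sigma'$ of $Q_\rho$ both start at the point $m_2\cap L$, and both contain the projection $y'$ of $y$ to $L$ in their interiors. Since $\sigma'$ has length $\ell_0$, the other endpoint $w=s'\cap t$ satisfies $\dist(y',w)>\ell_0$. Orthogonal projection to $L$ does not increase distances, and it maps $y$ to $y'$ and the line of $t$ to $w$. Therefore $h_y(t)>\sinh\ell_0>1$, which contradicts~\eqref{eq:rough}.
\end{proof}

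\subsection{Rings of five faces}\label{subsec:rings}
The angle $3\pi/5$ in~\eqref{eq:omega} is too small to force $G^*$ to be a pentagon. We improve it by following a run into the neighbouring faces.

\begin{lemma}\label{lem:ring}
Let $\rho_0$ be a run of an untiled face $G_0$. Put $D_0=D_{\rho_0}$, and let $M$ be the face of $D_0$ that meets $Q_{\rho_0}$ in the new side of $\rho_0$. Let $Q_i$, $i\in\ZZ/5$, be the faces of $D_0$ adjacent to $M$, in cyclic order, with $Q_0=Q_{\rho_0}$. Then for every $i$:
\begin{enumerate}
\item the plane of $Q_i$ contains an untiled face $G_i$ of $B$, which is adjacent to $G_{i-1}$ and $G_{i+1}$;
\item $G_i$ has a run $\rho_i$ flanked by $G_i\cap G_{i-1}$ and $G_i\cap G_{i+1}$, with $D_{\rho_i}=D_0$ and with new side $Q_i\cap M$;
\item $\rho_i$ and $\rho_{i+1}$ end at the same endpoint of the edge $G_i\cap G_{i+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
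The sides of $Q_0$ adjacent to $Q_0\cap M$ are $Q_0\cap Q_{\pm1}$. So $\rho_0$ is flanked by $G_0\cap G_{\pm1}$, where $G_{\pm1}$ are untiled faces in the planes of $Q_{\pm1}$. Let $v$ be the end of $\rho_0$ on $G_0\cap G_1$. The third face of $B$ at $v$ is tiled. Hence, in $G_1$, the side $G_0\cap G_1$ is rough and the other side at $v$ is smooth. So $v$ is an end of a run $\rho_1$ of $G_1$. We have $\cT_{\rho_1}=\cT_v=\cT_{\rho_0}$, and therefore $D_{\rho_1}=D_0$ and $Q_{\rho_1}=Q_1$.

Let $L$ be the line of $G_0\cap G_1$ and $z$ the projection of $x$ to $L$. The point $z$ is also the projection to $L$ of both $x_{G_0}$ and $x_{G_1}$, and it is interior to both $G_0\cap G_1$ and $Q_0\cap Q_1$. Near $z$, the sector of $\rho_0$ contains the half of $L$ that points towards $v$ and not the other half. The same is true of the sector of $\rho_1$. So the new sides of $\rho_0$ and $\rho_1$ end at the same endpoint of $Q_0\cap Q_1$, namely the one on the same side of $z$ as $v$. This is the vertex $Q_0\cap Q_1\cap M$ of $D_0$.

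By Lemma~\ref{lem:short}, $\rho_1$ has just one new side, which must therefore be $Q_1\cap M$. The second side flanking $\rho_1$ then lies on the line of $Q_1\cap Q_2$, and across it there is an untiled face $G_2$ in the plane of $Q_2$. We repeat the argument. A face of $B$ is determined by its plane, so after five steps we reach a run of $G_0$ with new side $Q_0\cap M$. This run is $\rho_0$, because the sectors of distinct runs have disjoint interiors.
\end{proof}

\begin{lemma}\label{lem:reduced}
The reduced polygon of every untiled face is a pentagon, and every untiled face has at most one run.
\end{lemma}

\begin{proof}
Let $\rho_0$ be a run of an untiled face $G_0$. With the notation of Lemma~\ref{lem:ring}, put $p_i=h_x(G_i)<1$. By Lemma~\ref{lem:run} and~(F1), the outward normals of the faces $G_i$ are those of the sides of the regular pentagon $M$. Taking the inner product of~\eqref{eq:relation} with $-x$ and using the Cauchy--Schwarz inequality, we get
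\[
 \varphi^2(p_1+p_{-1})=p_2+p_{-2}+2\varphi p_0<2(1+\varphi p_0)\le2\sqrt{1+\varphi^2}\sqrt{1+p_0^2}.
\]
Let $\alpha,\beta$ be the heights, seen from $x_{G_0}$, of the two sides flanking $\rho_0$. By~\eqref{eq:projection},
\[
 \alpha+\beta=\frac{p_1+p_{-1}}{\sqrt{1+p_0^2}}<\frac{2\sqrt{1+\varphi^2}}{\varphi^2}<\frac32.
\]
The last inequality is equivalent to $16(\varphi+2)<9(3\varphi+2)$, that is, to $11\varphi>14$. Since $\rho_0$ is short, Lemma~\ref{lem:angles}(iii) now gives $\omega(\rho_0)>2\pi/3$.

This holds for every run. So, for any untiled face $G$, we have $c=0$, and~\eqref{eq:budget} improves to $a/3+2b/3<2$. By~\eqref{eq:count}, $5\le f_0(G^*)=a+2b<6$, and $G^*$ is a pentagon. By Lemma~\ref{lem:notregular} it has at most one new side, so $b\le1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}
\begin{proof}
Suppose first that some untiled face $G_0$ has a run $\rho_0$, and use the notation of Lemma~\ref{lem:ring}. Let $w_i$ be the endpoint of $G_i\cap G_{i+1}$ at which $\rho_i$ and $\rho_{i+1}$ do not meet. By Lemma~\ref{lem:reduced}, $\rho_i$ is the only run of $G_i$, and by Lemma~\ref{lem:run} its two flanking sides are distinct. Hence $w_i$ lies between two rough sides of $G_i$, and likewise between two rough sides of $G_{i+1}$. It is therefore a vertex of both $G_i^*$ and $G_{i+1}^*$.

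It follows that the pentagons $G_i^*$ and $G_{i+1}^*$ have a common side, joining $w_i$ to the vertex $Q_i\cap Q_{i+1}\cap M$ of $D_0$. Let $\tau_i$ be its length. In $G_i^*$, the new side $Q_i\cap M$ has length $\ell_0$ and lies between the sides of lengths $\tau_{i-1}$ and $\tau_i$. So~\eqref{eq:pentagon} gives
\[
 \coth\tau_{i-1}\coth\tau_i=\varphi\qquad(i\in\ZZ/5).
\]
Thus $\tau_{i-1}=\tau_{i+1}$ for all $i$. As $5$ is odd, all the $\tau_i$ are equal. Hence $\coth\tau_i=\sqrt\varphi$ and $\tau_i=\ell_0$. The pentagon $G_0^*$ now has three sides of length $\ell_0$, which contradicts Lemma~\ref{lem:notregular}.

So no untiled face has a run; in other words, no untiled face is adjacent to a tiled one. Since $\partial B$ is connected, either all faces are tiled or all are untiled. In the second case every face $G=G^*$ is a pentagon, by Lemma~\ref{lem:reduced}. Then $B$ is isometric to $D$ by Theorem~\ref{thm:andreev}, which is absurd because the faces of $D$ are tiled. Hence all faces of $B$ are tiled, and so is $B$.
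\end{proof}

\section{The farthest untiled facet}\label{sec:farthest}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}
Suppose that $P$ has an untiled facet. Fix $o\in\inter P$, and choose an untiled facet $B$ for which $h_o(B)$ is as large as possible. By Lemma~\ref{lem:projection}, the point $x=o_B$ lies in $\relint B$.

Let $G$ be an untiled face of $B$, and let $B'$ be the other facet of $P$ containing $G$. Some edge of $G$ has length outside $\ell_0\ZZ$, so $B'$ is untiled and $h_o(B')\le h_o(B)$. By~\eqref{eq:projection},
\[
 h_x(G)=\frac{h_o(B')}{\sqrt{1+h_o(B)^2}}\le\frac{h_o(B)}{\sqrt{1+h_o(B)^2}}<1.
\]
Proposition~\ref{prop:local} shows that $B$ is tiled, a contradiction. Hence all facets of $P$ are tiled. So $P$ is tiled, and the theorem follows from Lemma~\ref{lem:tiled}.
\end{proof}

\subsection{Gluing and cutting}\label{subsec:gluing}
Let $K(P)$ be the triangulation of the $3$-sphere dual to $\partial P$. The link of the vertex dual to a facet $F$ is dual to $\partial F$.

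Suppose that two compact right-angled polytopes $P_1,P_2\subset\HH^4$ have a common facet $F$ and lie on opposite sides of $H_F$. Along each $2$-face of $F$, the adjacent facets of $P_1$ and $P_2$ lie in one hyperplane, orthogonal to $H_F$, and merge into one facet. So $P=P_1\cup P_2$ is a compact right-angled polytope, whose vertices are the vertices of $P_1$ and $P_2$ outside $F$. Thus $K(P)$ is a vertex sum of $K(P_1)$ and $K(P_2)$, and
\begin{equation}\label{eq:glue}
 f_3(P)=f_3(P_1)+f_3(P_2)-2-f_2(F).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:andreev}]
The complex $K(Z)$ is the boundary of the $600$-cell. Consider a vertex sum of $K(P_1)$ and $K(P_2)$, taken at the vertices dual to facets $F_1$ and $F_2$. By Theorem~\ref{thm:andreev}, the given isomorphism of links is induced by an isometry $F_1\to F_2$. Extend it to an isometry of $\HH^4$ that carries $P_1$ to the side of $H_{F_2}$ opposite to $P_2$. The union of the two polytopes realizes the vertex sum. So every iterated vertex sum of copies of $K(Z)$ is realized.

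For the converse we use induction on $q(P)$. If $q(P)=1$, then $P$ is isometric to $Z$. Otherwise some wall separates two tiles of $P$. It cuts $P$ into two convex unions of fewer tiles, and these are right-angled by~(T1). As explained above, $K(P)$ is a vertex sum of their dual complexes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
After an isometry, $Z$ is a tile of the tessellation given by Theorem~\ref{thm:main}. The facets of $P$ lie in walls, so the reflections in them belong to the reflection group of $Z$. The two groups have fundamental domains $P$ and $Z$, so the index is $q(P)$. Finally, the reflection group of $Z$ has finite index in the simplex reflection group $[5,3,3,4]$, which is arithmetic by Vinberg's criterion~\cite{Vin67}.
\end{proof}

\section{Face numbers and volume}\label{sec:numbers}

Let $P\subset\HH^4$ be a compact right-angled polytope, with the tessellation given by Theorem~\ref{thm:main}. A wall is \emph{interior} if it meets $\inter P$. Fix a point $o$ in the interior of a tile of $P$. A facet $F$ of a tile $Y$ is a \emph{descent} of $Y$ if $H_F$ separates $Y$ from $o$. By~(F2), the outer halfspaces of nonadjacent facets of $Y$ are disjoint. So the descents of $Y$ are pairwise adjacent, and they correspond to the vertices of a simplex of the $600$-cell. Only the tile containing $o$ has no descent. Let $t_k$ be the number of tiles of $P$ with exactly $k$ descents, so that
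\begin{equation}\label{eq:q}
 q(P)=1+t_1+t_2+t_3+t_4.
\end{equation}

\begin{proposition}\label{prop:count}
The number of interior walls is $t_1$, and
\begin{equation}\label{eq:facets}
 f_3(P)=120+106\,t_1+101\,t_2+97\,t_3+94\,t_4.
\end{equation}
\end{proposition}

\begin{proof}
For a wall $H$, let $o_H$ be the projection of $o$ to $H$. Another wall through $o_H$ would be orthogonal to $H$ and would therefore contain $o$. So $o_H$ lies in the relative interior of a common facet of two tiles. We count the pairs $(Y,F)$ in which $Y$ is a tile of $P$ and $F$ is a facet of $Y$ containing $o_{H_F}$. Such a pair is \emph{negative} if $F$ is a descent of $Y$, and \emph{positive} otherwise.

First we count wall by wall. By~(T1), a wall $H$ that meets $P$ is either interior or the hyperplane of a facet of $P$. Let $B$ be a facet of $P$ with $H_B\ne H$. If $H_B$ is orthogonal to $H$, then $o_H$ lies strictly on the same side of $H_B$ as $o$. Otherwise $H$ is disjoint from $H_B$, and all of $H$ lies on that side. Hence $o_H\in\inter P$ if $H$ is interior, and $o_H$ is in the relative interior of a facet of $P$ if it is not. An interior wall thus gives one positive and one negative pair, and a facet of $P$ gives one positive pair. So the number of negative pairs is the number of interior walls, and $f_3(P)$ is the number of positive pairs minus the number of negative pairs.

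Next we count tile by tile. If $F,F'$ are adjacent facets of $Y$, then $\ip{o_{H_F}}{e_{F'}}$ has the same sign as $\ip o{e_{F'}}$. So $o_{H_F}\in F$ if and only if no descent of $Y$ is adjacent to $F$. Consequently $Y$ gives a negative pair exactly when it has a single descent, and there are $t_1$ negative pairs in all.

If $Y$ has $k$ descents, it gives $120-\nu_k$ positive pairs, where $\nu_k$ is the number of facets of $Y$ equal or adjacent to a descent. For $j=1,2,3,4$, the number of facets of $Z$ that are equal or adjacent to each of $j$ given pairwise adjacent facets is $13$, $7$, $5$ and $4$, respectively. By inclusion and exclusion, $\nu_0=0$ and
\[
 \nu_1=13,\qquad\nu_2=26-7=19,\qquad\nu_3=39-21+5=23,\qquad\nu_4=52-42+20-4=26.
\]
Therefore $f_3(P)=120+107t_1+101t_2+97t_3+94t_4-t_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:numbers}]
(i) The volume is $q\Vol(Z)$, and the bounds for $f_3(P)$ follow from~\eqref{eq:q} and~\eqref{eq:facets}. To realize a given $q$, form a chain of $q$ copies of $Z$ in which each intermediate copy is glued to its neighbours along two opposite facets. By Section~\ref{subsec:gluing}, this chain is right-angled and has $106q+14$ facets.

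(ii) Two distinct tiles of $P$ are separated by an interior wall, so $q\le2^{t_1}$. The descents of a tile of $P$ lie in distinct interior walls, so $t_k=0$ for $k>t_1$. Hence $t_1=0$ gives $(q,f_3)=(1,120)$, and $t_1=1$ gives $(q,f_3)=(2,226)$. If $t_1=2$, then $t_2\le1$, and $(q,f_3)$ is $(3,332)$ or $(4,433)$. If $t_1\ge3$, then $f_3(P)\ge438$.

The values $120$, $226$, $332$ and $438$ are attained by chains. The double of $Z$ has a facet made of two dodecahedra, and this facet has $17$ faces. Doubling again along it gives, by~\eqref{eq:glue}, a polytope with $2\cdot226-2-17=433$ facets.

(iii) Since $P$ is simple, $f_1=2f_0$, and Euler's relation gives $f_2=f_0+f_3$. The Gauss--Bonnet formula takes the form
\[
 \Vol(P)=\frac{\pi^2}{12}\,(f_0-4f_3+16);
\]
see~\cite[Proposition~3.2]{KP11} or~\cite[Lemma~8.1]{GZ26}. Comparing this with~(i), we obtain
\[
 f_0=4f_3+136q-16,\qquad f_1=2f_0,\qquad f_2=f_0+f_3.
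\]
If $q=2$, then $P$ consists of two tiles with a common facet, so it is the double of $Z$. In this case $f_3=226$, and all five bounds are equalities. If $q\ge3$, then $f_3\ge332$ by the proof of~(ii), and all five inequalities are strict.
\end{proof}

\subsection*{Questions}
We have only treated compact polytopes. Kolpakov~\cite{Kol26} showed that an ideal right-angled $4$-polytope is a chain of regular ideal $24$-cells if each of its facets is a regular ideal octahedron or the double of one. Our argument locates a tessellation by means of a finite vertex, so it does not apply to ideal polytopes as it stands.

\begin{question}
Is every ideal right-angled polytope in $\HH^4$ a union of regular ideal $24$-cells with disjoint interiors?
\end{question}

The complex $K(P)$ is flag and has no induced cycles of length four. Our proof is metric throughout, and it does not decide whether these two properties alone force the lower bound of Guo and Zheng.

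\begin{question}
Does every flag triangulation of the $3$-sphere without induced $4$-cycles have at least $120$ vertices?
\end{question}

\end{document}
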